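\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{mdef}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\NF}{\mathcal{N}}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sign}{sign}

\title[Critical well-posedness for KP II in three dimensions]
{Well-posedness for the three-dimensional Kadomtsev-Petviashvili II
equation in the critical Sobolev space}
\author{Claude}
\date{Autonomous unpublished manuscript}

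\begin{document}

\begin{abstract}
We prove that the Kadomtsev-Petviashvili II equation on $\R^3$ is globally
well-posed for small real data in the scale invariant space
$\dot H^{\frac12,0}(\R^3)$. For real data of any size it is locally
well-posed in this space and in $H^{s,0}(\R^3)$, $s\ge\frac12$.
In contrast to the critical theory on the plane, the flow map is not twice
differentiable, and there are arbitrarily small solutions which do not
scatter. In the corresponding Besov space with $\ell^1$ summation the flow
map is analytic near the origin and small solutions scatter. This settles
the two borderline cases left open by Koch and Li.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Kadomtsev-Petviashvili II equation with two
transverse variables,
\begin{equation}\label{eq:kp}
(u_t+u_{xxx}+(u^2)_x)_x+\Delta_yu=0,\quad (t,x,y)\in\R\times\R\times\R^2,
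\quad u(0)=u_0 .
\end{equation}
It describes weakly nonlinear waves which travel almost parallel to the
$x$-axis, see \cite{KP}. It is invariant under the scaling
\begin{equation}\label{eq:scal}
u\mapsto\la^2u(\la^3t,\la x,\la^2y)
\end{equation}
and under Galilean transformations, which shear the frequencies by
$(\xi,\eta)\mapsto(\xi,\eta+c\xi)$. The non-isotropic Sobolev space which
respects both symmetries is $\HH:=\dot H^{\frac12,0}(\R^3)$. We also use the
spaces $H^{s,0}$ and a Besov space $\BB\subset\HH$. The norms are
\[
\|f\|_{\HH}=\||\xi|^{\frac12}\hat f\|_{L^2},\qquad
\|f\|_{H^{s,0}}=\|\jb{\xi}^{s}\hat f\|_{L^2},\qquad
\|f\|_{\BB}=\sum_{\la\in2^\Z}\la^{\frac12}\|f_\la\|_{L^2},
\]
where $f_\la$ is the part of $f$ with $|\xi|\sim\la$.

With one transverse variable the critical space is
$\dot H^{-\frac12,0}(\R^2)$. Bourgain \cite{Bo} solved the equation in $L^2$,
and Takaoka and Tzvetkov \cite{TT} and Isaza and Mej\'ia \cite{IM} reached
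$s>-\frac13$. Hadac \cite{Ha} covered all $s>-\frac12$. Hadac, Herr and Koch
\cite{HHK} treated the critical space, where the flow map is analytic and
small solutions scatter. Scattering for large localised data has recently
been proved by Chen \cite{Ch}.

For \eqref{eq:kp}, Tzvetkov \cite{Tz} proved local well-posedness for
$u_0,\partial_x^{-1}u_0\in H^s(\R^3)$, $s>\frac32$. After the work of Isaza,
L\'opez and Mej\'ia \cite{ILM}, Hadac's thesis \cite{Ha2} lowered the
requirement to more than half a derivative in $x$, together with an
arbitrarily small amount of regularity involving $y$.

The best result at the level of scaling is due to Koch and Li \cite{KL}.
They cut each region $|\xi|\sim\la$ into sectors on which $\eta/\xi$ varies by
$\la$. Their norm $l^ql^pL^2$ sums the $L^2$ norms in $\ell^p$ over the
sectors and then, with weight $\la^{1/2}$, in $\ell^q$ over $\la$. For
$1<p<2$ and $1\le q<\infty$ they obtain global well-posedness and scattering
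for small data, and for $p>2$ they show that the flow map is not twice
differentiable. The case $p=2$, which contains $\HH=l^2l^2L^2$ and
$\BB=l^1l^2L^2$, is not covered. They state as an open question whether the
flow map is smooth in these two spaces.

Our main results are the following two theorems. Solutions are defined in
Remark~\ref{rm:sol}.

\begin{theorem}\label{th:glob}
There is $\eps_0>0$ such that for every real $u_0\in\HH$ with
$\|u_0\|_\HH\le\eps_0$ equation \eqref{eq:kp} has a unique real solution on
$\R$. It satisfies
\[
\|u\|_{L^\infty(\R;\HH)}+\|u\|_{L^4(\R^4)}\ls\|u_0\|_\HH .
\]
For each compact interval $I$ the map $u_0\mapsto u$ is continuous into
$C(I;\HH)\cap L^4(I\times\R^3)$.
\end{theorem}

\begin{theorem}\label{th:loc}
For every real $\bar u_0\in\HH$ there are a neighbourhood $V\subset\HH$ and an
interval $I=[-T,T]$ such that \eqref{eq:kp} has a unique real solution on $I$
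for each real $u_0\in V$. The map $u_0\mapsto u$ is continuous into
$C(I;\HH)\cap L^4(I\times\R^3)$.

Let $s\ge\frac12$. Here and in Theorem~\ref{th:glob}, data in $H^{s,0}$ give
solutions in $C(I;H^{s,0})$, and the dependence is continuous in these norms.
\end{theorem}

The next theorem answers the question of Koch and Li. Its first part shows
that Theorems~\ref{th:glob} and \ref{th:loc} cannot be proved by Picard
iteration.

\begin{theorem}\label{th:smooth}
\textup{(a)} For $t\ne0$ the map $u_0\mapsto u(t)$ is not twice Fr\'echet
differentiable at $0$, neither in $\HH$ nor in $H^{\frac12,0}$.

\textup{(b)} The map $u_0\mapsto u$ is real analytic from a neighbourhood of
$0$ in $\BB$ to $C_b(\R;\BB)$.
\end{theorem}

Let $S(t)$ denote the group of the linear equation.

\begin{theorem}\label{th:scat}
Let $u$ be a solution from Theorem~\ref{th:glob}.

\textup{(a)} If $\sum_{\la\le1}\la^{\frac12}\|(u_0)_\la\|_{L^2}<\infty$, in
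particular if $u_0\in H^{\frac12,0}$ or $u_0\in\BB$, then $S(-t)u(t)$
converges in $\HH$ as $t\to\pm\infty$.

\textup{(b)} There are real data of arbitrarily small norm in $\HH$ for which
$S(-t)u(t)$ converges in neither direction.
\end{theorem}

\begin{rem}\label{rm:sol}
The space $\HH$ does not embed into the distributions. We identify its
elements with their Fourier transforms, so that each $f_\la$ is a function in
$L^2$. A \emph{solution} on a compact interval $I$ is an element
$u\in C(I;\HH)$ for which $\sum_\la u_\la$ converges in $L^4(I\times\R^3)$ and
\[
u_\la(t)=S(t-t_0)u_\la(t_0)-\int_{t_0}^tS(t-r)\partial_x(u^2)_\la(r)\,dr
\]
for all $\la$ and $t,t_0\in I$. Here $u^2$ is the square of the sum. On a
non-compact interval we require this on every compact subinterval. For data in
$H^{\frac12,0}$ this is the usual integral equation.
\end{rem}

\begin{rem}
The difficulty lies in the interaction of a high frequency with a very low one
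$\xi_1$, where the resonance function vanishes like $\xi_1$. We start from the
idea with which Hadac \cite{Ha} treats this interaction on the plane. He splits
the low frequency factor into a part resembling a free wave and a part produced
by the nonlinearity. The second part inherits from $\partial_x(u^2)$ a zero at
$\xi_1=0$, which compensates the zero of the resonance function. Identity
\eqref{eq:hom} below is a differential form of this splitting, and the forced
part is harmless for the same reason as in \cite{Ha}.

In three dimensions the free part is not harmless. Each dyadic frequency $\mu$
contributes a term of size $\mu^{1/2}\|u_\mu\|_{L^2}$, and these numbers are
only square summable. However, the contributions are skew-adjoint operators.
We remove them by a product of unitary exponentials, ordered by the size of the
resonance function, and we show that this product does not destroy the
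dispersive estimate.
\end{rem}

\begin{rem}
Several tools come from elsewhere. Normal forms go back to Shatah \cite{Sh}.
Frequency envelopes and gauges built one scale at a time are due to Tao
\cite{Ta}. Rodnianski and Tao \cite{RT} prove Strichartz estimates for a gauge
with unbounded phase by a $TT^*$ argument. Ifrim and Tataru \cite{IT} combine a
bounded normal form with a gauge for the paradifferential part. The
decomposition into Galilean sectors is taken from \cite{KL}. On the plane, Chen
\cite{Ch} constructs $L^2$ solutions which fail to scatter because of a slowly
accumulating phase. His proof uses inverse scattering, which plays no role
here.
\end{rem}

Our conventions are as follows.
\begin{itemize}
\item Frequencies are written $k=(\xi,\eta)$, and $v=\eta/\xi\in\R^2$ is the
\emph{slope} of $k$. We put $\omega(k)=\xi^3-|\eta|^2/\xi$,
$S(t)=e^{it\omega(D)}$ and $\D=\partial_t-i\omega(D)$. Equations $\D\phi=f$ are
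understood in Duhamel form.
\item The letters $\la,\mu,\nu,M$ denote elements of $2^\Z$, and $K$ denotes an
element of $\{1,2,4,\dots\}$.
\item $\psi\ge0$ is smooth, even, supported in $\frac12\le|\xi|\le2$ and equal
to $1$ near $\pm1$, with $\sum_\la\psi(\xi/\la)=1$. We set
$f_\la=P_\la f=\psi(D_x/\la)f$.
\item $\varphi_1\in C_0^\infty(\R^2)$ is real, equals $1$ on $|\rho|\le1$ and
vanishes on $|\rho|\ge2$. For $K>1$ let
$\varphi_K(\rho)=\varphi_1(\rho/K)-\varphi_1(2\rho/K)$.
\item For the time interval $I$ under consideration, $L^pX=L^p(I;X)$, and
$\|\cdot\|_p$ is the norm of $L^p(I\times\R^3)$. Norms in space alone are
written $\|\cdot\|_{L^p}$.
\item We fix $\mu_0=2^{-10}$, $\sigma=\frac1{24}$ and $\gamma=\frac1{200}$.
\end{itemize}

\section{The solution spaces and bilinear multipliers}

\begin{mdef}
Let $Z=L^4_yL^3_x$, with the norm in $x$ taken first, and let
$Z'=L^{4/3}_yL^{3/2}_x$. For functions on $I\times\R^3$ we define
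\[
\|\phi\|_{X_\la}=\la^{\frac12}\|\phi\|_{L^\infty L^2}
+\la^{\frac1{12}}\|\phi\|_{L^4Z},\qquad Y=L^1L^2+L^{\frac43}Z'.
\]
A \emph{unit wave} is a function $\phi\in C(I;L^2)$ with $\D\phi\in L^1L^2$ and
Fourier support in $\frac18\le|\xi|\le8$. We let $\Pi$ be a smooth real cut-off
in $\xi$ which equals $1$ on this set and has compact support in $\xi\neq0$.
\end{mdef}

The scaling \eqref{eq:scal} with dyadic parameter preserves $\|u\|_4$ and
shifts the sequence $\|u_\la\|_{X_\la}$. The inequalities of Bernstein and of
Littlewood-Paley in $x$ give
\begin{equation}\label{eq:LP}
\|u_\la\|_4\ls\|u_\la\|_{X_\la},\qquad
\|u\|_{L^\infty\HH}+\|u\|_4\ls\Big(\sum_\la\|u_\la\|_{X_\la}^2\Big)^{\frac12}.
\end{equation}

\begin{prop}\label{pr:free}
We have
\begin{equation}\label{eq:disp}
\|S(t)\Pi\|_{L^1\to L^\infty}\ls|t|^{-\frac32},\qquad
\|S(t)\Pi\|_{Z'\to Z}\ls|t|^{-\frac12}\jb t^{-\frac16}.
\end{equation}
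Unit waves satisfy, for any $t_0\in I$,
\begin{align}
\|\phi\|_{X_1}&\ls\|\phi(t_0)\|_{L^2}+\|\D\phi\|_Y,\label{eq:str}\\
\|\phi\|_{X_1}&\ls\|\phi\|_2+\|\D\phi\|_{L^2L^2+L^{4/3}Z'}
\qquad\text{if }|I|\ge1.\label{eq:str2}
\end{align}
\end{prop}

\begin{proof}
Evaluating the Gaussian integral in $\eta$ gives
\[
S(t)\Pi f(x,y)=\frac ct\int
\big(e^{-t\partial_x^3}\partial_x\Pi f(\cdot,y')\big)
\Big(x+\frac{|y-y'|^2}{4t}\Big)\,dy'.
\]
By van der Corput's lemma, $e^{-t\partial_x^3}\partial_x\Pi$ maps $L^1(\R)$ to
$L^\infty(\R)$ with norm $O(\jb t^{-1/2})$. This gives the first bound. By
interpolation it maps $L^{6/5}$ to $L^6$ with norm $O(\jb t^{-1/3})$. Hence
$S(t)\Pi$ maps $L^1_yL^{6/5}_x$ to $L^\infty_yL^6_x$ with norm
$O(|t|^{-1}\jb t^{-1/3})$. The second bound is the midpoint between this and
the $L^2$ bound; see \cite{BP} for interpolation of mixed norms.

Estimate \eqref{eq:str} follows by the $TT^*$ argument and the
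Hardy-Littlewood-Sobolev inequality, see \cite{GV}. That argument uses only
unitarity and the bound $|t|^{-1/2}$ from $Z'$ to $Z$.

For \eqref{eq:str2}, cut $I$ into intervals $J$ of length between $1$ and $2$.
Apply \eqref{eq:str} on $J$, with $t_0$ a minimum point of $\|\phi(t)\|_{L^2}$
on $J$, and add the fourth powers.
\end{proof}

For $k_3=k_1+k_2$ put $\rho=\xi_2(v_1-v_2)=\xi_3(v_1-v_3)$. The resonance
function is
\begin{equation}\label{eq:res}
\begin{split}
\Omega:=\omega(k_3)-\omega(k_1)-\omega(k_2)
&=\xi_1\Big(3\xi_2\xi_3+\frac{|\rho|^2}{\xi_2\xi_3}\Big)\\
&=\frac{\xi_2\xi_3}{\xi_1}\big(3\xi_1^2+|v_3-v_2|^2\big).
\end{split}
\end{equation}
In each bracket the two terms have the same sign.

\begin{mdef}
A \emph{symbol of type $(\la_1,\la_2,\la_3;L)$ and size $a$} is a smooth
function $m$ of $(\xi_i,v_i)_{i=1,2,3}$ with two properties. It is supported
where $|\xi_i|\sim\la_i$ and $|v_i-v_l|\ls L$ for all $i,l$. Moreover, $m$ and
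all its iterated derivatives by the vector fields $\xi_i\partial_{\xi_i}$ and
$L\partial_{v_i}$ are $O(a)$. We set
\[
\widehat{T_m(f,g)}(k_3)=(2\pi)^{-3}\int m(k_1,k_3-k_1,k_3)\,
\hat f(k_1)\hat g(k_3-k_1)\,dk_1 .
\]
\end{mdef}

Only the values of $m$ for $k_3=k_1+k_2$ and on the Fourier supports of the
arguments matter. Cut-offs which equal $1$ there will be inserted without
mention. The product rule reads
\begin{equation}\label{eq:leib}
\D T_m(f,g)=T_m(\D f,g)+T_m(f,\D g)-iT_{\Omega m}(f,g).
\end{equation}

\begin{lemma}\label{le:mult}
Let $m$ have type $(\la_1,\la_2,\la_3;L)$ and size $1$. Then
\begin{align}
\|T_m(f,g)\|_{L^2}&\ls\|f\|_{L^4}
\min\big(\|g\|_{L^4},\la_1^{\frac1{12}}\|g\|_Z\big),\label{eq:m1}\\
\|T_m(f,g)\|_{Z'}&\ls\min(\la_1,\la_3)^{\frac1{12}}\|f\|_{L^4}\|g\|_{L^2},
\label{eq:m2}\\
\|T_m(f,g)\|_{Z'}&\ls\la_1^{\frac16}\|f\|_{L^2}\|g\|_Z,\label{eq:m3}\\
\|T_m(f,g)\|_{L^2}&\ls\|f\|_{L^2}\|g\|_{L^\infty},\label{eq:m4}\\
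\|T_m(f,g)\|_{X}&\ls\la_1^{\frac32}L\|f\|_{L^2}\|g\|_X,
\qquad X\in\{L^2,Z,Z'\}.\label{eq:m5}
\end{align}
For $X=L^2$ one may replace $\la_1$ in \eqref{eq:m5} by any $\la_i$. If
$\la_2\sim\la_3\sim1$, then for all $r,r'\in\R$
\begin{equation}\label{eq:m6}
\|S(r)T_m(f,S(r')g)\|_Z\ls\la_1^{\frac32}L^2\|f\|_{L^2}\|g\|_{Z'}.
\end{equation}
The roles of $(f,\la_1)$ and $(g,\la_2)$ may be exchanged.
\end{lemma}

\begin{proof}
For $j\in\Z^2$ let $\Gamma_j$ be the multiplier $\chi(\xi/\la,v/L-j)$, where
$\chi\in C_0^\infty((\R\setminus\{0\})\times\R^2)$ equals $1$ on a sufficiently
large compact set. We call $\Gamma_j$ a sector projection of aperture $L$. In
the linear coordinates
\begin{equation}\label{eq:coord}
\Big(\frac\xi\la,\frac{\eta-Lj\xi}{\la L}\Big)
\end{equation}
its symbol is a fixed test function. The corresponding change of the space
variables multiplies each norm $L^q_yL^p_x$ by a constant independent of $j$.
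So the $\Gamma_j$ have uniformly integrable kernels, and they are uniformly
bounded on all these spaces. Their symbols have bounded overlap. Interpolation
between $L^2\to\ell^2L^2$ and the bounds with values in $\ell^\infty$ gives
\begin{equation}\label{eq:orth}
\|\Gamma_jf\|_{\ell^2L^2}\ls\|f\|_{L^2},\qquad
\|\Gamma_jf\|_{\ell^4X}\ls\|f\|_X\quad(X=L^4,Z,Z').
\end{equation}
The second endpoints are $L^\infty$, $L^\infty_yL^6_x$ and $L^1_yL^{6/5}_x$
respectively. Bernstein's inequality in the coordinates \eqref{eq:coord} now
yields
\begin{equation}\label{eq:bern}
\|\Gamma_jf\|_{\ell^2L^\infty}\ls\la^{\frac32}L\|f\|_{L^2},\qquad
\|\Gamma_jf\|_{\ell^4L^2}\ls L^{\frac12}\|f\|_{Z'}\quad\text{if }\la\sim1.
\end{equation}

Write $m=\sum_jm_j$ by a partition of unity in $v_1/L$. In the coordinates
\eqref{eq:coord} for $k_1,k_2,k_3$, the $m_j$ form a bounded family of test
functions on $\R^9$. They are therefore Fourier transforms of uniformly
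integrable functions, and
\[
|\jb{T_m(f,g),h}|\ls\sum_j\|\Gamma_jf\|_{V_1}\|\Gamma_jg\|_{V_2}
\|\Gamma_jh\|_{V_3}
\]
for any mixed Lebesgue spaces $V_1,V_2,V_3$ which satisfy H\"older's relation.
Here $\Gamma_j$ is taken with $\la=\la_i$ in the $i$-th factor. We choose
$(V_1,V_2,V_3)$ as follows:
\begin{itemize}
\item $(L^4,L^4,L^2)$ or $(L^4_yL^6_x,Z,L^2)$ for \eqref{eq:m1};
\item $(L^4_yL^6_x,L^2,Z)$ or $(L^4,L^2,L^4)$ for \eqref{eq:m2};
\item $(L^2_yL^3_x,Z,Z)$ for \eqref{eq:m3} and $(L^2,L^\infty,L^2)$ for
\eqref{eq:m4};
\item $(L^\infty,X,X')$ for \eqref{eq:m5}, with $L^\infty$ in any position if
$X=L^2$;
\item $(L^\infty,L^2,L^2)$ for \eqref{eq:m6}.
\end{itemize}
In each case the claim follows from Bernstein's inequality in $x$,
\eqref{eq:orth}, \eqref{eq:bern} and H\"older's inequality in $j$.
\end{proof}

\section{Strichartz estimates with a low frequency potential}\label{se:lin}

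Fix a real even $p\in C_0^\infty(\R)$ with $p=1$ on $[-1,1]$. In order to
construct solutions we work with the family of equations
\begin{equation}\label{eq:kpN}
\D u=-\partial_xF,\qquad F=p(D_x/N)(u^2),\qquad 0<N\le\infty.
\end{equation}
The case $N=\infty$ is \eqref{eq:kp}. The family is invariant under scaling,
and all constants below are independent of $N$. We put $q(\xi)=\xi p(\xi/N)$.
In this section $u$ is a solution of \eqref{eq:kpN} on a compact interval $I$
with
\begin{equation}\label{eq:hyp}
\|u\|_{L^\infty\HH}\le R,\qquad\|u\|_4\le\delta\le1 .
\end{equation}
In particular $\|F\|_2\ls\delta^2$.

Let $\zeta$ be a real even cut-off which equals $1$ on $\frac14\le|\xi|\le4$
and is supported in $\frac18\le|\xi|\le8$. For $M:=\mu K^2\le\mu_0$ let
\[
\alpha=(q(\xi_2)+q(\xi_3))\,\zeta(\xi_2)\zeta(\xi_3)\varphi_K(\rho),
\]
and define the time dependent operators
\[
A_{\mu,K}=T_{i\alpha}(u_\mu,\cdot),\qquad
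B_{\mu,K}=T_{\alpha/\Omega}(u_\mu,\cdot),\qquad
W_{\mu,K}=-T_{\alpha/\Omega}(\partial_xF_\mu,\cdot).
\]
By \eqref{eq:res}, the symbols $\alpha$ and $\alpha/\Omega$ have type
$(\mu,1,1;K)$ and sizes $1$ and $M^{-1}$. By \eqref{eq:leib},
\begin{equation}\label{eq:hom}
[\D,B_{\mu,K}]=-A_{\mu,K}+W_{\mu,K}.
\end{equation}
The first term on the right would also be present if $u_\mu$ were a free wave.
The second is due to the nonlinearity, and in it $\partial_x$ cancels the
factor $\mu^{-1}$ in $M^{-1}$.

With $d_\mu=\mu^{1/2}\|u_\mu(t)\|_{L^2}$, Lemma~\ref{le:mult} gives
\begin{gather}
\|B_{\mu,K}\|_{X\to X}\ls K^{-1}d_\mu\quad(X=L^2,Z,Z'),\qquad
\|A_{\mu,K}\|_{L^2\to L^2}\ls MK^{-1}d_\mu,\label{eq:AB}\\
\|W_{\mu,K}\|_{Z\to Z'}\ls K^{-2}\mu^{\frac16}\|F_\mu\|_{L^2},\qquad
\|W_{\mu,K}\|_{L^2\to L^2}\ls K^{-1}\mu^{\frac32}\|F_\mu\|_{L^2}.\label{eq:W}
\end{gather}
We write $A_M$, $B_M$, $W_M$ for the sums over all $(\mu,K)$ with $\mu K^2=M$.
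Further, $A=\sum_{M\le\mu_0}A_M$ and $A_{<M_0}=\sum_{M<M_0}A_M$, so that
\begin{equation}\label{eq:tail}
\|A_{<M_0}\|_{L^2\to L^2}\ls M_0\|u\|_{L^\infty\HH}.
\end{equation}
The involution $(k_1,k_2,k_3)\mapsto(-k_1,k_3,k_2)$ preserves $\rho$ and
$\alpha$ and changes the sign of $\Omega$. Consequently $A_M$ and $B_M$ are
skew-adjoint on $L^2$ if $u$ is real.

\begin{theorem}\label{th:lin}
For each $R$ there is $\delta>0$ such that, if $u$ is real and satisfies
\eqref{eq:hyp}, then every unit wave obeys
\[
\|\phi\|_{X_1}\ls_R\|\phi(t_0)\|_{L^2}+\|(\D+A)\phi\|_Y .
\]
\end{theorem}

The proof rests on three lemmas. The first explains why we group the operators
according to $M$.

\begin{lemma}\label{le:comm}
Let $M_i=\mu_iK_i^2$ with $M_2\le M_1\le\mu_0$. Form $B_{\mu_1,K_1}$ with a
function $f$ in place of $u_{\mu_1}$, and $A_{\mu_2,K_2}$ with a function $g$
in place of $u_{\mu_2}$. Then
\[
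\|[B_{\mu_1,K_1},A_{\mu_2,K_2}]\|_{Z\to Z'}
\ls(\mu_1\mu_2)^{\frac1{12}}\|f\|_{L^4}\|g\|_{L^4}.
\]
\end{lemma}

\begin{proof}
Write the two symbols as $\beta(k_1,k)$ and $a(k_2,k)$, where $k_1$, $k_2$ and
$k$ are the frequencies of $f$, of $g$ and of the argument $h$. The commutator
is the trilinear multiplier with symbol
\[
m=[\beta(k_1,k+k_2)-\beta(k_1,k)]\,a(k_2,k)
-[a(k_2,k+k_1)-a(k_2,k)]\,\beta(k_1,k).
\]
On its support $|\xi|\sim1$ and $|v_i-v|\ls K_i$. Consider the vector fields
$\xi_i\partial_{\xi_i}$, $K_i\partial_{v_i}$, $\partial_\xi$ and
$\min(K_1,K_2)\partial_v$. In the coordinates $(\xi,v)$ the shift
$k\mapsto k+k_i$ has the increment
\[
\Big(\xi_i,\ \frac{\xi_i}{\xi+\xi_i}(v_i-v)\Big).
\]
This increment and all its derivatives by these vector fields are
$O(\mu_iK_i)$, and $\mu_iK_i\le M_1\le1$. The functions
$\partial_{\xi,v}\beta$ and $\partial_{\xi,v}a$, with all their derivatives by
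the vector fields, are $O(M_1^{-1})$ and $O(1)$ respectively. Write each
bracket as an integral along the increment. It follows that $m$ and all its
derivatives by the vector fields are $O(1)$.

From now on only this property is used, so by symmetry we may assume
$K_2\le K_1$. Write $m=\sum_jm_j$ by a partition of unity in $v_1/K_1$. On the
support of $m_j$ the slopes of $k_1$, $k_2$, $k$ and $k+k_1+k_2$ lie within
$O(K_1)$ of $K_1j$. We may therefore insert sector projections $\Gamma_j$ of
aperture $K_1$ on $f,g,h$ and on the dual function $h'$.

Fourier inversion in $k_1$ alone, in the coordinates \eqref{eq:coord}, gives
\[
m_j=\int_{\R^3}e^{ik_1\cdot z_j(z)}m_{j,z}(k_2,k)\,\jb z^{-4}dz,
\]
where $z_j$ is linear and $m_{j,z}$ has type $(\mu_2,1,1;K_2)$ and size $O(1)$,
uniformly in $j$ and $z$. The exponential translates $f$. By \eqref{eq:m1} and
Bernstein's inequality in $x$, the contribution of $m_j$ to the pairing with
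$h'$ is at most a constant times
\begin{multline*}
\sup_z\|\Gamma_jf\|_{L^4_yL^6_x}
\|T_{m_{j,z}}(\Gamma_jg,\Gamma_jh)\|_{L^2}\|\Gamma_jh'\|_Z\\
\ls(\mu_1\mu_2)^{\frac1{12}}\|\Gamma_jf\|_{L^4}\|\Gamma_jg\|_{L^4}
\|\Gamma_jh\|_Z\|\Gamma_jh'\|_Z .
\end{multline*}
All four sequences are in $\ell^4$ by \eqref{eq:orth}.
\end{proof}

We now define the gauge. For $M\le\mu_0$ and $0\le\theta\le1$ let
\[
G_M=e^{B_{\mu_0}}e^{B_{\mu_0/2}}\cdots e^{B_M},\qquad G_{2\mu_0}=1,\qquad
G_{M,\theta}=G_{2M}e^{\theta B_M}.
\]
These operators commute with $\Pi$, and they are unitary if $u$ is real. By
\eqref{eq:AB} and the Cauchy-Schwarz inequality,
$\sum_{M'\ge M}\|B_{M'}\|_{X\to X}\ls R\sqrt{\log(1/M)}$ at each time. Hence
\begin{equation}\label{eq:G}
\|G_{M,\theta}^{\pm1}\|_{X\to X}\le e^{CR\sqrt{\log(1/M)}}\ls_RM^{-\gamma},
\qquad X=L^2,Z,Z'.
\end{equation}
By \eqref{eq:hom}--\eqref{eq:W}, $S(-t)B_M(t)S(t)$ is the strong integral of a
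function with integrable operator norm on $L^2$. So $[\D,\cdot]$ obeys the
product rule on these operators and their power series, and $G_M^{\pm1}$ maps
unit waves to unit waves.

\begin{lemma}\label{le:E}
For $M_0\le\mu_0$ and $G=G_{M_0}$ we have
\[
[\D,G]G^{-1}=-A+A_{<M_0}+E,\qquad\|E\|_{L^2(I;\,Z\to Z')}\ls_R\delta^2,
\]
uniformly in $M_0$.
\end{lemma}

\begin{proof}
Let $\Ad_{M,\theta}V=G_{M,\theta}VG_{M,\theta}^{-1}$. The product rule and
\eqref{eq:hom} give
\[
[\D,G]G^{-1}=\sum_{M\ge M_0}\int_0^1\Ad_{M,\theta}(W_M-A_M)\,d\theta .
\]
We have $\partial_\theta\Ad_{M',\theta}V=\Ad_{M',\theta}[B_{M'},V]$ and
$\Ad_{M',0}=\Ad_{2M',1}$. Using this with $V=A_M$ for all $M'\ge M$, we find
\begin{equation}\label{eq:E}
E=\sum_{M\ge M_0}\int_0^1\Ad_{M,\theta}W_M\,d\theta
-\sum_{M'\ge M\ge M_0}\int_0^1\kappa\,\Ad_{M',\theta}[B_{M'},A_M]\,d\theta,
\end{equation}
where $\kappa=1$ for $M'>M$ and $\kappa=1-\theta$ for $M'=M$. Sum \eqref{eq:W}
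and Lemma~\ref{le:comm} over the apertures, recalling $\mu=M/K^2$. In
$L^2(I;Z\to Z')$ the norm of $W_M$ is then $O(M^{1/6}\delta^2)$, and that of
$[B_{M'},A_M]$ is $O((MM')^{1/12}\delta^2)$. The conjugations cost
$M^{-2\gamma}$ and $M'^{-2\gamma}$ by \eqref{eq:G}, so both series converge.
\end{proof}

\begin{lemma}\label{le:disp}
Let $U(t)=G_{M_0}(t)S(t)$. Uniformly in $M_0$,
\[
\|U(t)\Pi U(t')^{-1}\|_{Z'\to Z}\ls_R|t-t'|^{-\frac12},\qquad t,t'\in I.
\]
\end{lemma}

\begin{proof}
Differentiate $G_{M,\theta}(t)S(t-t')\Pi G_{M,\theta}(t')^{-1}$ in $\theta$ and
sum over $M$. Since $\Pi B_M=B_M\Pi=B_M$, we obtain
\[
U(t)\Pi U(t')^{-1}=S(t-t')\Pi+\sum_{M\ge M_0}\ \sum_{\mu K^2=M}
\int_0^1G_{M,\theta}(t)D_{\mu,K}G_{M,\theta}(t')^{-1}d\theta,
\]
where
\[
D_{\mu,K}=B_{\mu,K}(t)S(t-t')-S(t-t')B_{\mu,K}(t')
=\int_{t'}^tS(t-r)[\D,B_{\mu,K}](r)S(r-t')\,dr .
\]
Let $\tau=|t-t'|$. The first expression, with \eqref{eq:disp} and
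\eqref{eq:AB}, gives
\[
\|D_{\mu,K}\|_{Z'\to Z}\ls_RK^{-1}\tau^{-\frac12}\jb\tau^{-\frac16}.
\]
The second, with \eqref{eq:hom} and \eqref{eq:m6}, gives
\[
\|D_{\mu,K}\|_{Z'\to Z}\ls\mu^{\frac32}K^2
\Big|\int_{t'}^t\big(\|u_\mu\|_{L^2}+M^{-1}\mu\|F_\mu\|_{L^2}\big)dr\Big|
\ls_RM\jb\tau .
\]
The geometric mean with weights $\frac9{10}$ and $\frac1{10}$ is at most
$K^{-9/10}M^{1/10}\tau^{-1/2}$. This is still summable after multiplication by
$M^{-2\gamma}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lin}]
Let $f=(\D+A)\phi$. By Lemma~\ref{le:E},
\begin{equation}\label{eq:duh}
U(t)^{-1}\phi(t)=U(t_0)^{-1}\phi(t_0)
+\int_{t_0}^tU(r)^{-1}\big(f-E\phi-A_{<M_0}\phi\big)(r)\,dr .
\end{equation}
The operators $U(t)$ are unitary. By Lemma~\ref{le:disp} the $TT^*$ argument
applies to them exactly as it does to $S(t)$. Therefore
\[
\|\phi\|_{X_1}\ls_R\|\phi(t_0)\|_{L^2}+\|f\|_Y+(\delta^2+M_0|I|)\|\phi\|_{X_1}.
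\]
The left side is finite by \eqref{eq:str}. Let $M_0\to0$ and choose $\delta$
small.
\end{proof}

\begin{rem}\label{rm:cplx}
Theorem~\ref{th:lin} also holds for complex $u$ if in addition
$\|u\|_{L^\infty\BB}\le R$. In that case $\sum_M\|B_M\|_{X\to X}\ls R$, so the
$G_{M_0}^{\pm1}$ are uniformly bounded on $L^2$, $Z$ and $Z'$. It then suffices
to apply \eqref{eq:str} to $G_{M_0}^{-1}\phi$ and to use Lemma~\ref{le:E}. The
rest of this section and the next one use the reality of $u$ only through
Theorem~\ref{th:lin}.
\end{rem}

The last lemma of this section compares two potentials. Primes mark the objects
which belong to a second solution $u'$ of \eqref{eq:kpN}, with parameter $N'$.

\begin{lemma}\label{le:H}
Let $u,u'$ satisfy \eqref{eq:hyp}, with $N,N'\ge8$. Assume that
\[
\|(u-u')_\mu\|_{X_\mu}+\|(F-F')_\mu\|_2\le d\max(\mu,M_0)^{\frac\sigma3},
\qquad\mu\le\mu_0,
\]
for some $d\geq 0$ and some $M_0\le\min(\mu_0,|I|^{-1})$. Then
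$H=G_{M_0}(G'_{M_0})^{-1}$ satisfies $\|H-1\|_{X\to X}\ls_Rd$ for $X=L^2,Z,Z'$.
Moreover, for every unit wave $\phi'$ and $f'=(\D+A')\phi'$,
\[
\|(\D+A)H\phi'-f'\|_Y\ls_Rd\,\big(\|f'\|_Y+\|\phi'\|_{X_1}\big).
\]
\end{lemma}

\begin{proof}
Since $N,N'\ge8$, the symbols are the same for both solutions. By
\eqref{eq:AB}, $\|B_M-B'_M\|_{X\to X}\ls dM^{\sigma/3}$ for $M\ge M_0$. Insert
this into
\[
H-1=\sum_{M\ge M_0}G_{2M}\big(e^{B_M}e^{-B'_M}-1\big)(G'_{2M})^{-1}.
\]
As $\frac\sigma3>2\gamma$, the first claim follows from \eqref{eq:G}.

Changing one factor at a time, and bounding the other factors as in
\eqref{eq:G}, we also get
$\|G_{M,\theta}^{\pm1}-(G'_{M,\theta})^{\pm1}\|_{X\to X}\ls_RdM^{-\gamma}$.
Now change one factor at a time in \eqref{eq:E}. The operator $W_M$ is linear
in $F$ and the commutators are bilinear in $u$. So the proof of
Lemma~\ref{le:E} gives $\|E-E'\|_{L^2(I;Z\to Z')}\ls_Rd$. In addition,
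$\|A_{<M_0}-A'_{<M_0}\|_{L^2\to L^2}\ls dM_0$ by \eqref{eq:AB}.

Put $\tilde E=E+A_{<M_0}$. Lemma~\ref{le:E}, applied to both gauges, shows that
\[
(\D+A)H-H(\D+A')=\tilde EH-H\tilde E'
=\tilde E-\tilde E'+\tilde E(H-1)-(H-1)\tilde E'.
\]
The right side maps $X_1$ to $Y$ with norm $O_R(d)$, because $M_0|I|\le1$.
Finally, $\|(H-1)f'\|_Y\ls_Rd\|f'\|_Y$.
\end{proof}

\section{The main nonlinear estimates}

For $s\ge\frac12$ we associate with $u(t_0)$ the frequency envelope
\begin{equation}\label{eq:env}
c_\la=\sum_\mu\min\Big(\big(\tfrac\la\mu\big)^\sigma,
\big(\tfrac\mu\la\big)^s\Big)\,\mu^{\frac12}\|u_\mu(t_0)\|_{L^2}.
\end{equation}
It satisfies $c_\mu\le\max((\mu/\la)^\sigma,(\la/\mu)^s)c_\la$. By Young's
inequality,
\[
\|c\|_{\ell^2}\ls\|u(t_0)\|_\HH,\quad
\|c\|_{\ell^1}\ls\|u(t_0)\|_\BB,\quad
\|\jb\la^{s-\frac12}c_\la\|_{\ell^2}\ls\|u(t_0)\|_{H^{s,0}}.
\]
The map $u(t_0)\mapsto c$ is Lipschitz in each of these norms. Unless stated
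otherwise we take $s=\frac12$.

\begin{theorem}\label{th:apriori}
Given $R$ and $s$, there is $\delta>0$ such that every real solution of
\eqref{eq:kpN} with \eqref{eq:hyp} satisfies
\[
\|u_\la\|_{X_\la}\ls_{R,s}c_\la\qquad\text{for all }\la .
\]
\end{theorem}

\begin{theorem}\label{th:diff}
Given $R$, there is $\delta>0$ with the following property. Let $|I|=1$, and
let $u,u'$ be real solutions of \eqref{eq:kpN} with parameters
$N\le N'\le\infty$. Assume that both satisfy \eqref{eq:hyp} and that
\begin{equation}\label{eq:high}
\|u_\la\|_{X_\la}\le\delta,\quad\|u'_\la\|_{X_\la}\le\delta
\qquad\text{for }\la\ge1.
\end{equation}
Then $w=u-u'$ satisfies
\[
\sup_\la\jb\la^{-\sigma}\|w_\la\|_{X_\la}\ls_R\|w(t_0)\|_\HH+N^{-\sigma}.
\]
\end{theorem}

For frequencies with $\la^3|I|\le1$ we shall only need the following rescaled
form of \eqref{eq:str}. If $\D u=-\partial_xF$, then
\begin{equation}\label{eq:low}
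\|u_\la\|_{X_\la}\ls\la^{\frac12}\|u_\la(t_0)\|_{L^2}
+(\la^3|I|)^{\frac12}\|F_\la\|_2 .
\end{equation}
The other frequencies are rescaled to $\la=1$, and then $|I|\ge1$.

At frequency $1$ we split the nonlinearity as
\begin{equation}\label{eq:split}
P_1\partial_xF=Au_1+Q(u,u).
\end{equation}
To describe $Q$, let $\tilde g=\sum_{1/4\le\la\le4}g_\la$ and note that
\[
P_1(u^2)=2\sum_{\mu\le\mu_0}P_1(u_\mu\tilde u)
+\sum_{\la_1,\la_2>\mu_0}P_1(u_{\la_1}u_{\la_2}).
\]
Thus $Q(f,g)$ is the sum of the following terms.
\begin{itemize}
\item[(i)] $T_m(f_\mu,\tilde g)$ for $\mu K^2\le\mu_0$, with
\[
m=i\big[2q(\xi_3)\psi(\xi_3)-(q(\xi_2)+q(\xi_3))\psi(\xi_2)\big]\varphi_K(\rho).
\]
After the substitution $\xi_3=\xi_1+\xi_2$ the bracket vanishes at $\xi_1=0$.
So $m$ has type $(\mu,1,1;K)$ and size $\mu$.
\item[(ii)] $T_m(f_\mu,\tilde g)$ for $\mu\le\mu_0<\mu K^2$, with
$m=2iq(\xi_3)\psi(\xi_3)\varphi_K(\rho)$. This symbol has type $(\mu,1,1;K)$
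and size $1$.
\item[(iii)] $T_m(f_{\la_1},g_{\la_2})$ for $\la_1,\la_2>\mu_0$ and $K\ge1$,
with
\[
m=iq(\xi_3)\psi(\xi_3)\varphi_K\big((v_3-v_2)/\la_1\big).
\]
Only $\la_1\sim\la_2$ contributes. The symbol has type
$(\la_1,\la_2,1;K\la_1)$ and size $1$.
\end{itemize}
Let $\NF(f,g)$ be the same sum with $m$ replaced by $im/\Omega$. We use the
first formula in \eqref{eq:res} for (i) and (ii), and the second for (iii). The
new symbols then have the sizes
\[
K^{-2},\qquad(\mu K^2)^{-1},\qquad(K\la_1)^{-2}.
\]
Their sums over the relevant $K$ are $O(1)$, $O(1)$ and $O(\la_1^{-2})$.

Define
\[
b=\NF(u,u),\qquad
\mathcal C=-\NF(\partial_xF,u)-\NF(u,\partial_xF),\qquad\phi=u_1+b .
\]
Apply \eqref{eq:m5} with the smallest of the three frequencies, and recall that
$K\gs\mu^{-1/2}$ in (ii). This shows that the series for $b$ converges
absolutely in $C(I;L^2)$ and the series for $\mathcal C$ in $L^2L^2$.

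The series for $Q(u,u)$ converges to the function in \eqref{eq:split} when it
is tested against functions with Fourier transform in $C_0^\infty$. Indeed, the
sum over $K$ converges by dominated convergence, and the sum over the
frequencies converges because $\sum u_\la$ converges in $L^4$. So
\eqref{eq:leib} may be applied termwise. Hence $b$ and $\phi$ are unit waves
with
\begin{equation}\label{eq:nf}
\D b=Q(u,u)+\mathcal C,\qquad(\D+A)\phi=f:=\mathcal C+Ab .
\end{equation}

\begin{lemma}\label{le:nf}
Let $|I|\ge1$ and let $u$ satisfy \eqref{eq:hyp}.

\textup{(a)} We have $\|b\|_{X_1}+\|f\|_{L^{4/3}Z'}\ls e$, where
\[
e=\delta\sum_{1/4\le\la\le4}\|u_\la\|_{X_\la}
+\sum_{\la\ge\mu_0}\la^{-1}\big(\delta\|u_\la\|_4+\|F_\la\|_2\big).
\]

\textup{(b)} Let $u'$ satisfy \eqref{eq:hyp} as well, let $N,N'\ge8$ and put
$w=u-u'$. Assume that for all $\la$
\[
\|u_\la\|_{X_\la}+\|u'_\la\|_{X_\la}\ls_R1,\qquad
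\|w_\la\|_{X_\la}+\|(F-F')_\la\|_2\le d\jb\la^\sigma .
\]
Then
\[
\|b-b'\|_{X_1}+\|f-f'\|_{L^{4/3}Z'}\ls_R\delta^{\frac12}d+\|(F-F')_1\|_2 .
\]
\end{lemma}

\begin{proof}
Write $A[g]$ for the operator $A$ formed with $g$ in place of $u$. For fixed
$\mu$ the sum over $K$ in $A[g]$ is a single symbol of size $1$, whose aperture
is the largest admissible $K$. Below, $\sum_\mu$ runs over $\mu\le\mu_0$, and
$\sum'$ runs over the pairs in (iii). From \eqref{eq:m1}, \eqref{eq:m2} and
H\"older's inequality in time we get
\begin{align*}
\|\NF(g,h)\|_2+\|A[g]h_1\|_2&\ls
\sum\nolimits_\mu\|g_\mu\|_4
\min\big(\|\tilde h\|_4,\mu^{\frac1{12}}\|\tilde h\|_{L^4Z}\big)\\
&\qquad+\sum\nolimits'\la_1^{-2}\|g_{\la_1}\|_4\|h_{\la_2}\|_4,\\
\|\NF(\partial_xg,h)\|_{L^{4/3}Z'}&\ls
\sum\nolimits_\mu\mu\|g_\mu\|_2\|\tilde h\|_4
+\sum\nolimits'\la_1^{-1}\|g_{\la_1}\|_2\|h_{\la_2}\|_4,\\
\|\NF(g,\partial_xh)\|_{L^{4/3}Z'}&\ls
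\sum\nolimits_\mu\mu^{\frac1{12}}\|g_\mu\|_4\|\tilde h\|_2
+\sum\nolimits'\la_1^{-1}\|g_{\la_1}\|_4\|h_{\la_2}\|_2,\\
\|A[g]h\|_{L^{4/3}Z'}&\ls\sum\nolimits_\mu\mu^{\frac1{12}}\|g_\mu\|_4\|h\|_2 .
\end{align*}

For (a), these estimates show that $\|b\|_2$, $\|Au_1\|_2$,
$\|\mathcal C\|_{L^{4/3}Z'}$ and $\|Ab\|_{L^{4/3}Z'}$ are $O(e)$. By
\eqref{eq:split} the same holds for $\|Q(u,u)\|_2$. The bound for $\|b\|_{X_1}$
now follows from \eqref{eq:str2} and \eqref{eq:nf}.

For (b), the symbols are the same for both solutions, so we can change one
factor at a time. In the first estimate the choice $g=w$, $h=u$ gives
\[
d\sum\nolimits_\mu\min(\delta,C_R\mu^{\frac1{12}})
+d\delta\sum\nolimits'\la_1^{\sigma-2}\ls_R\delta^{\frac12}d .
\]
The choice $g=u'$, $h=w$ gives $O(\delta d)$. This bounds $b-b'$ and
$Au_1-A'u_1'$ in $L^2L^2$. By \eqref{eq:split} it also bounds the difference of
the terms $Q$, up to $C\|(F-F')_1\|_2$.

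Each term of $\mathcal C-\mathcal C'$ contains one factor $w$ or $F-F'$ and one
factor of norm $O(\delta)$. Its norm is $O(\delta d)$, since $\sigma<1$.
Finally, $Ab-A'b'=A[w]b+A'(b-b')$, and $\|b\|_2\ls e\ls_R\delta$. We conclude
with \eqref{eq:str2} as before.
\end{proof}

\begin{lemma}\label{le:prod}
For $u,w\in L^4(I\times\R^3)$ we have
\begin{multline*}
\|P_\la(uw)\|_2\ls\|u\|_4\sum_{\mu\ge\la/16}\big(\tfrac\la\mu\big)^{\frac1{12}}
\|w_\mu\|_{X_\mu}\\
+\sum_{\mu<\la/16}\|w_\mu\|_4
\min\Big(\|u\|_4,\big(\tfrac\mu\la\big)^{\frac1{12}}
\sup_\nu\|u_\nu\|_{X_\nu}\Big).
\end{multline*}
If $w=u$, the second sum may be omitted.
\end{lemma}

\begin{proof}
Bernstein's inequality from $L^{12/7}_x$ to $L^2_x$ gives
$\|P_\la(uw_\mu)\|_2\ls\la^{1/12}\|u\|_4\|w_\mu\|_{L^4Z}$. This accounts for the
first sum. If $\mu<\la/16$, only the frequencies $\sim\la$ of $u$ contribute.
We then put both factors in $L^4$, or else $w_\mu$ in $L^4_{t,y}L^6_x$ and the
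other factor in $L^4Z$. For the last claim let
$u_{\rm lo}=\sum_{\mu<\la/16}u_\mu$ and use
$P_\la(u^2)=P_\la((u+u_{\rm lo})(u-u_{\rm lo}))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:apriori}]
Let $x_\la=\|u_\la\|_{X_\la}$. If $\la=1$ and $|I|\ge1$, then
Theorem~\ref{th:lin}, \eqref{eq:nf} and Lemma~\ref{le:nf}(a) give
\[
x_1\le\|\phi\|_{X_1}+\|b\|_{X_1}\ls_R\|u_1(t_0)\|_{L^2}+e .
\]
We rescale this for $\la^3|I|\ge1$ and use \eqref{eq:low} for the other $\la$.
The result is
\begin{equation}\label{eq:rec}
x_\la\ls_Rc_\la+\delta\sum_{\la/4\le\mu\le4\la}x_\mu
+\sum_{\mu\ge\mu_0\la}\frac\la\mu\big(\delta\|u_\mu\|_4+\|F_\mu\|_2\big).
\end{equation}
The first and the last term are $O_{R,s}(1)$. By \eqref{eq:low}, $x_\la$ grows
at most like $\jb\la^{3/2}$. For small $\delta$, iteration of \eqref{eq:rec}
therefore shows that $\sup_\la x_\la<\infty$.

Next we insert \eqref{eq:LP} and Lemma~\ref{le:prod} into \eqref{eq:rec} and
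obtain
\[
x_\la\ls_Rc_\la+\delta\sum_{\mu\ge\mu_0\la/16}
\big(\tfrac\la\mu\big)^{\frac1{12}}x_\mu .
\]
For $\eps>0$ the number $\Xi=\sup_\la x_\la/(c_\la+\eps)$ is finite. Since
$\sigma<\frac1{12}$, it satisfies $\Xi\ls_{R,s}1+\delta\,\Xi$. Choose $\delta$
small and let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:diff}]
By Theorem~\ref{th:apriori} all norms $\|u_\la\|_{X_\la}$ and
$\|u'_\la\|_{X_\la}$ are $O_R(1)$. In particular
$\Xi=\sup_\la\jb\la^{-\sigma}\|w_\la\|_{X_\la}$ is finite. The difference
$F-F'$ is the sum of $p(D_x/N)((u+u')w)$ and a function with Fourier support in
$|\xi|\ge N$ and $L^2L^2$ norm $O(1)$. Lemma~\ref{le:prod} therefore gives
\begin{equation}\label{eq:FF}
\|(F-F')_\la\|_2\ls_R\jb\la^\sigma\big(\delta^{\frac12}\Xi+N^{-\sigma}\big).
\end{equation}
It suffices to prove, for every $\la$, that
\begin{equation}\label{eq:goal}
\jb\la^{-\sigma}\|w_\la\|_{X_\la}\ls_R
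\|w(t_0)\|_\HH+\delta^{\frac12}\Xi+N^{-\sigma}.
\end{equation}
For $\la\le1$ this follows from \eqref{eq:low} and \eqref{eq:FF}. For
$\la\ge N/8$ the left side is $O_R(N^{-\sigma})$.

Let $1\le\la\le N/8$ and rescale this frequency to $1$. The interval now has
length $\la^3$, and both truncation parameters are at least $8$. The rescaled
functions satisfy
\[
\|w_\mu\|_{X_\mu}+\|(F-F')_\mu\|_2\ls_R\jb{\la\mu}^\sigma(\Xi+N^{-\sigma})
\]
for all $\mu$. So Lemma~\ref{le:nf}(b) applies, and so does Lemma~\ref{le:H}
with $M_0=\mu_0\la^{-3}$, both with $d=C_R\la^\sigma(\Xi+N^{-\sigma})$. By
\eqref{eq:high} and Lemma~\ref{le:nf}(a) we have
$\|\phi'\|_{X_1}+\|f'\|_Y\ls_R\delta$. Write
\[
w_1=(\phi-H\phi')+(H-1)\phi'-(b-b').
\]
The last two terms in $X_1$, and the function
\[
(\D+A)(\phi-H\phi')=f-f'-\big((\D+A)H\phi'-f'\big)
\]
in $Y$, have norm $O_R(\delta^{1/2}d+\|(F-F')_1\|_2)$. Apply
Theorem~\ref{th:lin} to $\phi-H\phi'$. This yields
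\[
\|w_1\|_{X_1}\ls_R\|w_1(t_0)\|_{L^2}+\delta^{\frac12}d+\|(F-F')_1\|_2 .
\]
Undoing the scaling and using \eqref{eq:FF}, we arrive at \eqref{eq:goal}.
\end{proof}

\section{Proof of Theorems~\ref{th:glob}--\ref{th:scat}}

By scaling, Theorem~\ref{th:diff} applies to any interval whose length is a
power of $8$. Condition \eqref{eq:high} then concerns the frequencies with
$\la^3|I|\ge1$, and the constants depend on $|I|$.

For $N<\infty$, \eqref{eq:LP} and \eqref{eq:low} bound the Duhamel term of
\eqref{eq:kpN} in $C(I;\HH)\cap L^4$ by $C(N^3|I|)^{1/2}\|u\|_4^2$. So the
contraction principle gives a solution $u^N$ on an interval which depends only
on $N$ and $\|u_0\|_\HH$. This solution depends holomorphically on $u_0$, is
real for real data, and can be continued as long as its norm in $\HH$ stays
bounded.

\begin{proof}[Proof of Theorems~\ref{th:glob} and \ref{th:loc}]
\emph{Uniqueness.} Let two real solutions agree at $t_0$. On short intervals
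containing $t_0$ both satisfy \eqref{eq:hyp}, with a fixed $R$ and with
$\delta$ as small as we please. By Theorem~\ref{th:apriori} their norms in
$X_\la$ are $O_R(c_\la)$, and $c_\la\to0$ as $\la\to\infty$. On a still shorter
interval, therefore, the rescaled condition \eqref{eq:high} holds.
Theorem~\ref{th:diff} with $N=\infty$ shows that the solutions agree near
$t_0$. By connectedness they agree everywhere.

\emph{Large data.} Let $R=\|\bar u_0\|_\HH+2$, take $\delta$ from
Theorems~\ref{th:apriori} and \ref{th:diff}, and let $0<\kappa<1$ be small in
terms of $R$ and $\delta$. Choose first $\Lambda$, then $I=[-T,T]$ with
$|I|\in8^\Z$, and then $V$, such that for $u_0\in V$
\[
\|(c_\la)_{\la\ge\Lambda}\|_{\ell^2}\le\kappa,\quad\Lambda^3|I|\le\kappa,\quad
\|S(t)u_0\|_4\le\tfrac\delta4,\quad\|u_0\|_\HH\le R-1 .
\]
Suppose that $u^N$ satisfies \eqref{eq:hyp} on a subinterval containing $0$.
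Use Theorem~\ref{th:apriori} for $\la\ge\Lambda$ and \eqref{eq:low} for
$\la<\Lambda$. On that subinterval we get
\[
\|u^N-S(t)u_0\|_{L^\infty\HH}+\|u^N-S(t)u_0\|_4\le C_R\kappa^{\frac12}
\le\tfrac\delta4 .
\]
By continuity, $u^N$ exists and satisfies \eqref{eq:hyp} on all of $I$.
Moreover $\|u^N_\la\|_{X_\la}\ls_Rc_\la$, which implies the rescaled condition
\eqref{eq:high}.

Theorem~\ref{th:diff} now shows that $u^N_\la$ is a Cauchy sequence in $X_\la$
for each $\la$, as $N\to\infty$. Since $c\in\ell^2$, \eqref{eq:LP} gives
convergence in $C(I;\HH)\cap L^4$. The limit solves \eqref{eq:kp} and obeys the
same bounds.

If $u_0^n\to u_0$ in $V$, then Theorem~\ref{th:diff} gives convergence of each
dyadic piece. The envelopes converge in $\ell^2$, so their tails are uniformly
small. Hence the solutions converge in $C(I;\HH)\cap L^4$.

\emph{Small data.} Take $R=1$, and let $\eps_0$ be small compared with
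$\delta$. On an interval containing $0$ where $u^N$ satisfies \eqref{eq:hyp},
Theorem~\ref{th:apriori} and \eqref{eq:LP} improve both bounds in
\eqref{eq:hyp} to $C\|u_0\|_\HH$. So $u^N$ is global and
\begin{equation}\label{eq:globenv}
\|u^N_\la\|_{X_\la(\R)}\ls c_\la .
\end{equation}
Theorem~\ref{th:diff} applies on every interval of length $1$. Going through
these intervals one after another, we obtain existence and continuous
dependence as above. The limit $u$ also satisfies \eqref{eq:globenv}.

\emph{Higher regularity.} Let $u_0^n\to u_0$ in $H^{s,0}$. We already know that
$u^n\to u$ in $C(I;\HH)\cap L^4$. Cut $I$ into finitely many intervals on which
Theorem~\ref{th:apriori}, with this $s$, applies to $u$ and to $u^n$ for large
$n$. On an interval containing $0$ the envelopes converge in $\ell^2$ with
weight $\jb\la^{s-1/2}$. So the parts with frequency $\la>1$ belong to
$C(H^{s,0})$ and converge there. For the remaining parts the same follows from
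Duhamel's formula, because $(u^n)^2\to u^2$ in $L^2L^2$. Repeat this on the
adjacent intervals.
\end{proof}

The negative results use one example. Let $g\ne0$ be real, with
$\hat g\in C_0^\infty$ supported where $\psi(\xi)=1$ and $|v|\le\frac18$.
Define a real function $a$ by
\[
\hat a(k)=\frac{i\sign\xi}{\xi^2\,|\log|\xi||}\qquad
\text{if }|\xi|\le\tfrac{\mu_0}4\text{ and }|v|\le\tfrac18,
\]
and $\hat a=0$ otherwise. Since $dk=\xi^2d\xi\,dv$, we have $a\in\HH$. Put
\[
\Theta(k)=\int_{|v_1|\le\frac18}\frac{2\xi\,dv_1}{3\xi^2+|v_1-v|^2},\qquad
l_\mu=\frac1{(2\pi)^3}\int_{|\xi|\le\frac{\mu_0}4}
\frac{\psi(\xi/\mu)\,d\xi}{|\xi|\,|\log|\xi||},
\]
and $L_M=\sum_{M\le\mu\le\mu_0}l_\mu$. On the support of $\hat g$ we have
$|\Theta|\sim1$. Moreover $L_M\ls\log(1/M)$, and $l_M\to0$ and $L_M\to\infty$
as $M\to0$.

\begin{lemma}\label{le:ex}
Let $\hat h\in H^1$ be supported in the support of $\hat g$, and let
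$\mu\le\mu_0$. If $m=(\xi_2+\xi_3)/\Omega$ or $m=2\xi_3/\Omega$, then
\[
\|T_m(a_\mu,h)-il_\mu\Theta(D)h\|_{L^2}\ls\mu\|\hat h\|_{H^1}.
\]
\end{lemma}

\begin{proof}
In the region of integration $|k_1|\ls\mu$, and \eqref{eq:res} gives
\[
m=\frac1{\xi_1}\,\frac{2\xi_2}{3\xi_2^2+|v_1-v_2|^2}+O(1).
\]
The error term is acceptable because $\|\widehat{a_\mu}\|_{L^1}\ls\mu$. In the
function $2\xi_2(3\xi_2^2+|v_1-v_2|^2)^{-1}\hat h(k_2)$ we replace
$k_2=k_3-k_1$ by $k_3$. This costs $O(\mu\|\hat h\|_{H^1})$ in $L^2(dk_3)$, and
$\|\xi_1^{-1}\widehat{a_\mu}\|_{L^1}\ls1$. The remaining integral over $k_1$
equals $il_\mu\Theta(k_3)\hat h(k_3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:smooth}]
(a) Let $u^\eps$ be the solution with datum $\eps h$, where
$h\in H^{\frac12,0}$ is real. By \eqref{eq:low} and \eqref{eq:globenv},
$u^\eps/\eps\to S(t)h$ in $L^4$ on compact time intervals. Hence, for each
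$\la$,
\[
\eps^{-2}P_\la\big(S(-t)u^\eps(t)-\eps h\big)\to-P_\la J_t(h,h),\quad
J_t(h,h')=\int_0^tS(-r)\partial_x\big(S(r)h\,S(r)h'\big)dr .
\]
Suppose that the flow map at time $t$ is twice differentiable at $0$ in one of
the two spaces. Taylor's formula and polarisation then give
$\|J_t(h,h')\|_\HH\ls\|h\|_{H^{1/2,0}}\|h'\|_{H^{1/2,0}}$. We apply this to
rescaled functions and find
\begin{equation}\label{eq:J}
\limsup_{\la\to\infty}\|J_{\la^3t}(h,h')\|_\HH\ls\|h\|_\HH\|h'\|_\HH .
\end{equation}

Take $h=a^M:=\sum_{M\le\mu\le\mu_0}a_\mu$ and $h'=g$. The right side of
\eqref{eq:J} is bounded in $M$. The bilinear symbol of $J_r$ is
$\xi_3(1-e^{-ir\Omega})/\Omega$, and $\nabla\Omega\ne0$ almost everywhere. By
the Riemann-Lebesgue lemma and Lemma~\ref{le:ex},
\[
\lim_{|r|\to\infty}\jb{J_r(a^M,g),\Theta(D)g}
=\jb{T_{\xi_3/\Omega}(a^M,g),\Theta(D)g}
=\tfrac i2L_M\|\Theta(D)g\|_{L^2}^2+O(1).
\]
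For small $M$ this contradicts \eqref{eq:J}.

(b) Let $u_0$ range over a small ball in the complex space $\BB$. By
\eqref{eq:low}, $u^N$ is continuous with values in $\BB$. We have
$\|c\|_{\ell^1}\ls\|u_0\|_\BB$. By Remark~\ref{rm:cplx}, the small data
argument above therefore applies with the additional bootstrap assumption
$\|u^N\|_{L^\infty\BB}\le1$. It shows that the $u^N$ are global and uniformly
bounded in $C_b(\R;\BB)$, and that $u^N_\la(t)\to u_\la(t)$ in $L^2$ for all
$\la$ and $t$, with $u\in C_b(\R;\BB)$.

Each map $u_0\mapsto u_\la(t)$ is a bounded pointwise limit of holomorphic
maps, so it is holomorphic. Finite sums of functionals
$u\mapsto\jb{u_\la(t),h}$ form a norming set for $C_b(\R;\BB)$. Since
$u_0\mapsto u$ is bounded, it is holomorphic with values in this space.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:scat}]
The two time directions are treated alike, so let $t\to+\infty$. Put
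\[
\Psi_M(t)=S(-t)G_M(t)^{-1}u_1(t).
\]
Let $I=[t_1,t_2]$ with $|I|\ge1$, and $\delta=\|u\|_{L^4(I\times\R^3)}$. By
\eqref{eq:globenv} the quantity $e$ of Lemma~\ref{le:nf} is
$O(\delta\|u_0\|_\HH)$. We use \eqref{eq:duh} with $\phi=u_1+b$, together with
Lemma~\ref{le:E}, \eqref{eq:tail} and the dual Strichartz estimate for $U$.
This gives
\begin{equation}\label{eq:Psi}
\|\Psi_M(t_2)-\Psi_M(t_1)\|_{L^2}\ls
\|u_0\|_\HH\big(\|u\|_{L^4(I\times\R^3)}+M|I|\,\|u_0\|_\HH\big).
\end{equation}

Let $M(t)\sim1/t$ be dyadic. We claim that for every $h\in L^2$
\begin{equation}\label{eq:triv}
\|(G_{M(t)}(t)^{\pm1}-1)S(t)h\|_{L^2}\to0 .
\end{equation}
By unitarity we may assume $\hat h\in C_0^\infty(\{\xi\ne0\})$, and the left
side is at most $\sum_{M\ge M(t)}\|B_M(t)S(t)h\|_{L^2}$. By \eqref{eq:AB},
\eqref{eq:m4}, \eqref{eq:disp} and \eqref{eq:globenv},
\[
\|B_{\mu,K}(t)S(t)h\|_{L^2}\ls_hc_\mu\min\big(K^{-1},K(Mt)^{-\frac32}\big)
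\le c_\mu K^{-\frac12}(Mt)^{-\frac38}.
\]
The sums $\sum_KK^{-1/2}c_{M/K^2}$ are bounded and tend to $0$ as $M\to0$. This
proves \eqref{eq:triv}.

(a) The assumption is invariant under scaling and implies
$\sum_{\mu\le1}c_\mu<\infty$. In view of \eqref{eq:globenv} it is therefore
enough to show that $S(-t)u_1(t)$ converges in $L^2$. By \eqref{eq:AB},
$G_M(t)$ converges in operator norm to a unitary operator $G_0(t)$ as $M\to0$,
uniformly in $t$. Let $M\to0$ in \eqref{eq:Psi}. Since $u\in L^4(\R^4)$, we see
that $S(-t)G_0(t)^{-1}u_1(t)$ has a limit $h$. By \eqref{eq:triv},
\[
u_1(t)=G_{M(t)}(t)S(t)h+o(1)=S(t)h+o(1).
\]

(b) Let $u_0=\eps(a+g)$, so that $u_1(0)=\eps g$. Suppose that
$S(-t)u_1(t)\to h$ in $L^2$. By \eqref{eq:triv}, $\Psi_M(1/M)\to h$ as $M\to0$.
Now \eqref{eq:Psi} on $[0,1/M]$ shows that
\begin{equation}\label{eq:stay}
\|G_M(0)^{-1}g-\eps^{-1}h\|_{L^2}\ls\eps
\end{equation}
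for all sufficiently small $M$, with a constant independent of $\eps$.

We compare $G_M(0)^{-1}g$ with $g^M:=e^{-i\eps L_M\Theta(D)}g$. On functions
with the Fourier support of $g$ we have $|\rho|\le1$, so only $K=1$
contributes, and $B_M(0)$ acts as $\eps T_{(\xi_2+\xi_3)/\Omega}(a_M,\cdot)$.
Duhamel's formula in the exponent, unitarity and Lemma~\ref{le:ex} give
\begin{align*}
\|e^{-B_M(0)}g^{2M}-g^M\|_{L^2}
&\le\sup_{0\le\theta\le1}\big\|(B_M(0)-i\eps l_M\Theta(D))
e^{-i\theta\eps l_M\Theta(D)}g^{2M}\big\|_{L^2}\\
&\ls\eps M\log(1/M).
\end{align*}
Summing over $M$ we obtain $\|G_M(0)^{-1}g-g^M\|_{L^2}\ls\eps$. Together with
\eqref{eq:stay} this gives $\|g^M-g^{M'}\|_{L^2}\ls\eps$ for all small $M$ and
$M'$.

However, $l_M\to0$ and $L_M\to\infty$. So there are arbitrarily small $M'<M$
with
\[
\tfrac12\le\eps(L_{M'}-L_M)\sup_{\operatorname{supp}\hat g}|\Theta|\le1 .
\]
For these, $\|g^M-g^{M'}\|_{L^2}\gs1$, because $|\Theta|\sim1$ on the support
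of $\hat g$. This is a contradiction for every sufficiently small $\eps>0$.
\end{proof}

\end{document}
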